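# The next-order term of the minimal Riesz and logarithmic energy on spheres, SO(3) and other manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge2$ and $-2<s<d$, with $s=0$ the logarithmic case. We prove that the term of order $N^{1+s/d}$ in the minimal $s$-energy of $N$ points on $\mathbb S^d$ has a limiting coefficient, as conjectured by Brauchart, Hardin and Saff, and we obtain a power-saving error term. The coefficient is universal: the same constant governs $\mathrm{SO}(3)$, projective spaces and general submanifolds. A randomized construction attains it. By universal optimality, it has the conjectured Epstein zeta value for $d=8,24$, and also for $d=2$ given the recently announced theorem on the triangular lattice.

## 1. Introduction

Throughout, $d\ge2$ and $-2<s<d$. Put
$$g(r)=r^{-s}\ \ (s>0),\qquad g(r)=-\log r\ \ (s=0),\qquad g(r)=-r^{-s}\ \ (s<0).$$
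For a finite set $X\subset\mathbb R^D$, let $E(X)=\sum_{x\ne y\in X}g(|x-y|)$. Let $\mathcal E(M,N)$ be the infimum of $E$ over $N$-point subsets of a $d$-dimensional manifold $M\subset\mathbb R^D$. On $\mathbb S^2$, the cases $s=1,0,-1$ are Thomson's problem, the energy in Smale's seventh problem, and the maximal sum of distances.

The term of order $N^{1+s/d}$ is the first term of $\mathcal E(M,N)$ that depends on the local arrangement of the points. Rakhmanov–Saff–Zhou [RSZ] and Kuijlaars–Saff [KS] conjectured that it has a limiting coefficient on $\mathbb S^2$. Brauchart–Hardin–Saff [BHS, §1 and Conjecture 3] posed the problem on all spheres.

### 1.1 Previous results

- **Order of magnitude.** On spheres the order $N^{1+s/d}$ is due to Beck, Wagner, Kuijlaars–Saff, Brauchart and others; see [BHS]. For projective spaces see [ADGMS], and for extensions to other submanifolds see [A26].
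- **Existence of the coefficient on spheres.** Bétermin and Sandier [BS] proved it for $(d,s)=(2,0)$, without a rate, using stereographic projection. To our knowledge all other cases were open.
- **Flat space.** In $\mathbb R^d$ with an external field, the coefficient exists for $s\ge d-2$ by work of Sandier–Serfaty, Rougerie–Serfaty and Petrache–Serfaty [PS]. That method represents the kernel by a second-order elliptic equation, which requires $s\ge d-2$. On flat tori the coefficient exists for $s>-1$ ([HSSS]; [L, Theorem 40]).
- **The rotation group.** For $s=0$, Beltrán, Carrasco, Ferizović and López-Gómez [BCFL] ask for the minimal energy on $\mathrm{SO}(3)$ and for constructions approaching it. Their best construction has linear coefficient $0.9190\ldots$, along a subsequence of $N$.

### 1.2 New results

A *periodic configuration* is a set $Y=\{y_1,\dots,y_n\}+\Lambda\subset\mathbb R^d$, where $\Lambda$ is a lattice and the $y_i$ are distinct modulo $\Lambda$. Its density is $\tau=n/\operatorname{covol}\Lambda$. It has *period at most $p$* if $\Lambda$ has a basis of vectors of length at most $p$.

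Fix a smooth $\eta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
$$\gamma_Y=\frac1n\sum_{i=1}^n\sum_{y\in Y}\delta_{y-y_i}-\tau\,dx,\qquad W^T(Y)=\int_{x\ne0}g(|x|)\,\eta(|x|/T)\,d\gamma_Y(x),$$
$$W(Y)=\lim_{T\to\infty}W^T(Y),\qquad e=e_{d,s}=\inf\{W(Y):Y\text{ periodic of density }1\}.$$
Section 2 shows that the limit exists and that $e$ is finite. For a lattice of covolume one with Epstein zeta function $\zeta_\Lambda$,
$$W(\Lambda)=\operatorname{sgn}(s)\,\zeta_\Lambda(s)\quad(s\neq0),\qquad W(\Lambda)=\zeta_\Lambda'(0)\quad(s=0).\tag{1}$$

**Theorem A.** *There is $\theta=\theta(d,s)>0$ with the following property. Let $M\subset\mathbb R^D$ be a compact smooth $d$-dimensional submanifold on which a group of isometries of $\mathbb R^D$ acts transitively. Let $|M|$ be its volume and $I$ the mean of $g(|x-y|)$ over $M\times M$. Then*
$$\mathcal E(M,N)=IN^2+e_{d,s}\,|M|^{-s/d}N^{1+s/d}+O(N^{1+s/d-\theta})\qquad(s\ne0),$$
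$$\mathcal E(M,N)=IN^2-\tfrac1dN\log N+\big(e_{d,0}+\tfrac1d\log|M|\big)N+O(N^{1-\theta})\qquad(s=0).$$

**Corollary 1.** *For $d=8$ and $d=24$, the constant $e_{d,s}$ is given by (1), with $\Lambda$ the $E_8$ and Leech lattice respectively. For $d=2$, the universal optimality of the triangular lattice, announced in [OAI], gives the same formula with $\Lambda$ triangular.*

These are the values conjectured in [KS, BHS]. For example, the case $d=2$ gives $\mathcal E(\mathbb S^2,N)=N^2-1.1061\ldots N^{3/2}+O(N^{3/2-\theta})$ in Thomson's problem. Nothing else in this paper depends on [OAI].

**Corollary 2.** *For the logarithmic energy in the Frobenius norm, there is a constant $C_{\mathrm{SO}(3)}$ such that*
$$\mathcal E(\mathrm{SO}(3),N)=-\tfrac{1+\log2}{2}N^2-\tfrac13N\log N+C_{\mathrm{SO}(3)}N+O(N^{1-\theta}),$$
*and $0.657<C_{\mathrm{SO}(3)}<0.666$.*

Theorem A follows from a result that needs no symmetry. Let $M\subset\mathbb R^D$ be any smooth, properly embedded $d$-manifold without boundary; $M=\mathbb R^d$ is allowed. Let $\mu=\rho\,d\mathrm{vol}$ be a probability measure on $M$, with $\rho$ bounded, compactly supported and continuous almost everywhere. Put
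$$\omega(t)=\int_M\operatorname*{osc}_{M\cap B(x,t)}\rho\ \,d\mathrm{vol}(x),\qquad \delta=\delta_N=N^{-1/(4d)}+\omega(N^{-1/(2d)})^{1/2}.$$
Then $\delta_N\to0$. It decays like a power of $N$ if $\rho$ is Hölder continuous or is the normalized indicator of a Lipschitz domain.

Let $U^\mu(x)=\int g(|x-y|)\,d\mu(y)$ and $I=\int U^\mu d\mu$. For an $N$-point set $X$, define
$$\mathcal F(X)=N^{-1-s/d}\Big(E(X)-2N\sum_{x\in X}U^\mu(x)+IN^2\Big)+\mathbf 1_{s=0}\frac{\log N}d .$$
Finally, put $\varphi_w(t)=w\,t^{1+s/d}$ if $s\ne0$, and $\varphi_w(t)=wt-\frac1dt\log t$ if $s=0$.

**Theorem B.** *There is $\theta=\theta(d,s)>0$ such that the following hold for large $N$.*

1. *Every $N$-point set $X\subset M$ satisfies $\mathcal F(X)\ge\int_M\varphi_e(\rho)-C\delta^\theta$.*
2. *Let $Y$ be periodic of density one, with period at most $\delta^{-1/(6d+14)}$ and $W(Y)\le C_0$. The construction of Section 6 turns $Y$ into a random $N$-point set $X\subset M$ with*
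$$\mathbb E\sum_{x\in X}\delta_x=N\mu,\qquad \mathbb E\,\mathcal F(X)\le\int_M\varphi_{W(Y)}(\rho)+C\delta^\theta .$$
3. *There is a configuration $Y$ of density one, satisfying this period bound, with $W(Y)\le e+C\delta^\theta$.*

*Here $C$ depends only on $d,s,M,\rho$ and, in part 2, on $C_0$. In particular, $\inf\mathcal F=\int_M\varphi_e(\rho)+O(\delta^\theta)$.*

Section 7 gives further consequences: sharp asymptotics for $L^2$ cap discrepancy, Thomson's problem on arbitrary surfaces, and the extension of the flat theory to $s<d-2$. We do not determine $e_{d,s}$ in other dimensions. Our $\theta$ is small, so the error is far from the $O(\log N)$ in Smale's problem.

### 1.3 Method

We write $g$ as a superposition of positive definite kernels of all length scales. Discarding the scales above $R$ gives a lower bound by a short-range energy, which is easy to localize on a manifold. The main step, Proposition 5, shows that this truncation changes the minimum by only a negative power of $R$. For the upper bound, we place smoothly weighted periodic patches on $M$ and round the weights to $0$ or $1$ without bias.

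Several ingredients have precedents. Bessel-kernel decompositions of Riesz energies appear in [HRS]. Moving one point of a minimizer is a classical device, associated in jellium with Lieb. Randomly translated crystals are used in [LLS]. The rounding step is pivotal sampling [DT], or pipage rounding [AS].

**Notation.** We write $A\lesssim B$ for $A\le CB$. The exponent $\theta>0$ may decrease from line to line. Functions of $r$ are also regarded as radial functions. Fourier transforms use $e^{-2\pi i\xi\cdot x}$.

## 2. Decomposition into scales

Let $q=2d+2$ and
$$b(r)=\frac1{\Gamma(q)}\int_0^\infty(4\pi t)^{-d/2}\exp\!\Big(-\frac{r^2}{4t}-t\Big)t^{q-1}\,dt .$$
As a mixture of Gaussians, $b$ is positive, decreasing, and positive definite on every $\mathbb R^D$. On $\mathbb R^d$ it is the Bessel kernel with $\hat b(\xi)=(1+4\pi^2|\xi|^2)^{-q}$. It is of class $C^{3d+3}$, and these derivatives decay exponentially.

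For a suitable $c=c(d,s)>0$ and every $R>0$,
$$g=G_R+K_R+\kappa_R,\tag{2}$$
where $\kappa_R$ is a constant and
$$G_R(r)=c\int_0^Rb(r/u)\frac{du}{u^{s+1}},\qquad K_R(r)=c\int_R^\infty\big(b(r/u)-b(0)\big)\frac{du}{u^{s+1}} .$$
Indeed, $r(G_R+K_R)'(r)=c\,r^{-s}\int_0^\infty b'(t)t^s\,dt$. The integral is negative and converges because $s>-2$, so $c$ can be chosen to make this equal to $rg'(r)$. Scaling and differentiating in $R$ give
$$\kappa_R=c\,b(0)R^{-s}/s\quad(s\ne0),\qquad \kappa_R=\kappa_1-\log R\quad(s=0).$$

The kernel $G_R(r)=R^{-s}G_1(r/R)$ is positive and decreasing, and $G_1$ decays exponentially. Its integral over $\mathbb R^d$ is
$$A_R=\frac{c\,R^{d-s}}{d-s}.$$
The kernel $K_R$ is continuous and $K_R(0)=0$. For every compactly supported signed measure $f$ on $\mathbb R^D$ of total mass zero,
$$\iint K_R(x-y)\,df(x)\,df(y)\ge0 .\tag{3}$$

**Lemma 3.** *Let $f$ be a signed measure on $\mathbb R^d$ with period at most $p$, mean zero, and total variation at most $v$ per unit volume. For $k>d$ and $\psi\in C^k_c(\mathbb R^d)$,*
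$$\Big|\int\psi\,df\Big|\le C_k\,v\,p^k\,\|\nabla^k\psi\|_{L^1}.$$

*Proof.* A nonzero vector of the dual lattice $\Lambda^*$ has a nonzero integer product with some basis vector. Hence $\Lambda^*$ is $1/p$-separated, and $\sum_{\xi\in\Lambda^*\setminus0}|\xi|^{-k}\lesssim p^k$. Now apply Poisson summation and the bound $|\hat\psi(\xi)|\lesssim|\xi|^{-k}\|\nabla^k\psi\|_{L^1}$. ∎

We have $|g^{(j)}(r)|\lesssim r^{2-j}$ for $r\ge1$. Apply Lemma 3 to $W^{T'}-W^T$ for $T\le T'\le2T$ and sum dyadically. This shows that $W(Y)$ exists and that
$$|W(Y)-W^T(Y)|\le C_k\,\tau\,p^k\,T^{d+2-k}\qquad(k\ge d+3,\ T\ge1).\tag{4}$$

The same estimate proves (1). For a lattice of covolume one, $\int_{x\neq0}|x|^{-z}\eta(|x|/T)\,d\gamma_\Lambda$ continues meromorphically in $z$ and converges locally uniformly on $\mathbb C\setminus\{d\}$ as $T\to\infty$. The limit is $\zeta_\Lambda(z)$ for $\operatorname{Re}z>d$, and hence everywhere.

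Define the *truncated energy*
$$W_R(Y)=\frac1n\sum_{i=1}^n\sum_{y\in Y\setminus\{y_i\}}G_R(y-y_i)-\tau A_R-\kappa_R .$$
Let $\hat f(\xi)=(\operatorname{covol}\Lambda)^{-1}\sum_j\exp(-2\pi i\xi\cdot y_j)$. Since $\partial_R\kappa_R=-c\,b(0)R^{-s-1}$, Poisson summation gives
$$W_{R'}(Y)-W_R(Y)=c\int_R^{R'}Q_u\frac{du}{u^{s+1}},\qquad Q_u=\int b(x/u)\,d\gamma_Y=\frac{u^d}{\tau}\sum_{\xi\in\Lambda^*\setminus0}\hat b(u\xi)|\hat f(\xi)|^2 .\tag{5}$$

**Lemma 4.** *$W_R(Y)$ increases to $W(Y)$ as $R\to\infty$.*

*Proof.* Monotonicity follows from (5). With $\eta_T=\eta(|\cdot|/T)$, (2) gives
$$W^T-W_R=\int_{x\neq0}G_R(\eta_T-1)\,d\gamma_Y+\kappa_R\int\eta_T\,d\gamma_Y+\int K_R\eta_T\,d\gamma_Y .$$
The first two terms tend to zero as $T\to\infty$, the second by Lemma 3. For $k=d+3$,
$$\|\nabla^k(K_R\eta_T)\|_{L^1}\le\|\nabla^kK_R\|_{L^1}+O_R(T^{-1}),\qquad\|\nabla^kK_R\|_{L^1}\lesssim R^{-3-s}.$$
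Lemma 3 then gives $|W-W_R|=O_Y(R^{-3-s})$. ∎

In particular, $e\ge-A_1-\kappa_1$. We also record the scaling relations. If $Y$ has density $\tau$, $Y'=\tau^{1/d}Y$ and $R'=\tau^{1/d}R$, then
$$\tau W_R(Y)=\varphi_{W_{R'}(Y')}(\tau),\qquad\tau W(Y)=\varphi_{W(Y')}(\tau).\tag{6}$$

## 3. Large scales contribute little to the minimum

For $n\ge1$ let $P=n^{1/d}$. Let $w(n)$ and $w_R(n)$ be the infima of $W$ and $W_R$ over the configurations $\{y_1,\dots,y_n\}+P\mathbb Z^d$. Put $\beta=(d-|s|)/2>0$.

**Proposition 5.** *For all $n$ and all $1\le R\le P$,*
$$0\le w(n)-w_R(n)\le C(d,s)\,R^{-\beta}.$$

*Proof.* The first inequality is Lemma 4. For the second, we allow repeated points, counted with multiplicity. This changes neither infimum: repetitions have infinite energy when $s\ge0$, and when $s<0$ both energies are continuous in $(y_i)$, by (5).

Let $Y$ minimize $W_R$. Let $\nu$ be its counting measure, $f=\nu-dx$, and $\mathbb T=\mathbb R^d/P\mathbb Z^d$. Set
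$$V=G_R*f,\qquad H=G_R-G_1\ge0,\qquad a=1+\int_1^Ru^{-s-1}du .$$
We shall show that $V$ has size $O(a)$ on average at scale $R$, and deduce that $Q_R$ is small.

*Step 1: moving one point.* Let $V_*=\inf V$. Since $V$ has mean zero, $V_*\le0$. Moving $y_i$ cannot lower the energy, and $G_R\geq0$. Therefore
$$\sum_{j\ne i}\sum_{z\in P\mathbb Z^d}G_R(y_i-y_j+z)\le\inf(G_R*\nu)=A_R+V_* .\tag{7}$$
Since $G_R\ge G_1(1)R^{-s}$ on $[0,R]$, there are $O(R^d)$ points within distance $R$ of each $y_i$. Consequently
$$\nu(B(x,R))\lesssim R^d\quad\text{for all }x.\tag{8}$$
Also $\sum_{z\in P\mathbb Z^d}H(z)\lesssim a$, because $R\le P$. Using $H\le G_R$ and $\int H=A_R-A_1$ in (7), we get
$$(H*f)(y_i)\le V_*+Ca\quad\text{for all }i.\tag{9}$$

*Step 2: weighted positivity.* There is $\varepsilon_0=\varepsilon_0(d)>0$ with the following property. If $h>0$ is smooth on $\mathbb T$ and $|\nabla^jh|\le\varepsilon_0R^{-j}h$ for $1\le j\le q$, then
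$$\int_{\mathbb T}h\,(H*f)\,df\ge0.\tag{10}$$

To see this, fix $u\in[1,R]$ and let $v=b(\cdot/u)*f$. Then $v\in C^q$ and $(1-u^2\Delta)^qv=u^df$. Integration by parts gives
$$u^d\int_{\mathbb T}hv\,df=\sum_{j=0}^q\binom qj\int_{\mathbb T}u^{2j}\,\nabla^j(hv)\cdot\nabla^jv\,dx .$$
By the Leibniz rule and $u\le R$,
$$u^j|\nabla^j(hv)-h\nabla^jv|\lesssim\varepsilon_0\,h\sum_{i<j}u^i|\nabla^iv| .$$
So the right side of the identity is at least $(1-C\varepsilon_0)\sum_j\int h\,u^{2j}|\nabla^jv|^2$, which is nonnegative for small $\varepsilon_0$. Integrating $\int hv\,df\ge0$ against $c\,u^{-s-1}du$ over $[1,R]$ proves (10).

*Step 3: bounding the potential.* Since $f=\nu-dx$, (9) and (10) give
$$\int_{\mathbb T}h\,(H*f)\,dx\le\int_{\mathbb T}h\,(H*f)\,d\nu\le(V_*+Ca)\int_{\mathbb T}h\,d\nu.\tag{11}$$
For $h=1$ the left side is zero. Hence $V\ge V_*\ge-Ca$ everywhere.

Next fix $x_0$ and take
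$$h(x)=\sum_{z\in P\mathbb Z^d}\big(1+\varepsilon^2|x-x_0+z|^2/R^2\big)^{-d},$$
with $\varepsilon=\varepsilon(d)$ small enough for Step 2 to apply. By (8), $\int_{\mathbb T}h\,d\nu\lesssim R^d$. Since $G_1*h\lesssim h$, we also have
$$\int_{\mathbb T}h\,(G_1*f)\,dx\le\int_{\mathbb T}(G_1*h)\,d\nu\lesssim R^d .$$
Add this to (11) and use $V_*\le0$. We obtain $\int_{\mathbb T}hV\,dx\le CaR^d$. Together with $V\ge-Ca$, this yields
$$R^{-d}\int_{\mathbb R^d}\frac{|V(x)|}{(1+|x-x_0|/R)^{2d}}\,dx\lesssim a\quad\text{for every }x_0.\tag{12}$$

*Step 4: from the potential to $Q_R$.* We have
$$\hat G_1(\xi)=c\int_0^1u^{d-s-1}\hat b(u\xi)\,du\gtrsim(1+|\xi|)^{s-d}.$$
Every derivative of $\hat b$ is bounded by a multiple of $\hat b$. The same is therefore true of $\hat G_1$, and of
$$\hat\Psi:=\hat b/\hat G_1^{\,2}\lesssim(1+|\xi|)^{-2d}.$$
Thus all derivatives of $\hat\Psi$ are integrable, and $|\Psi(x)|\lesssim(1+|x|)^{-2d}$.

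Let $\Psi_R=R^{-d}\Psi(\cdot/R)$. By (12), both $\|\Psi_R*V\|_\infty$ and the mean of $|V|$ are $O(a)$. Since $\hat V(\xi)=R^{d-s}\hat G_1(R\xi)\hat f(\xi)$ for $\xi\ne0$, (5) gives
$$Q_R=R^{2s-d}\sum_{\xi\neq0}\hat\Psi(R\xi)|\hat V(\xi)|^2=\frac{R^{2s-d}}{P^d}\int_{\mathbb T}V\,(\Psi_R*V)\,dx\lesssim R^{2s-d}a^2 .$$
Now $a$ is $O(1)$ if $s>0$, $O(\log 2R)$ if $s=0$, and $O(R^{-s})$ if $s<0$. In all cases
$$R^{-s}Q_R\lesssim R^{|s|-d}\log^2(2R)\lesssim R^{-\beta}.\tag{13}$$

*Step 5: iteration.* For $u\in[R,2R]$ we have $Q_u\le2^dQ_R$. Using $Y$ as a competitor at scale $2R$, we get from (5) and (13)
$$w_{2R}(n)\le w_R(n)+CR^{-\beta}.$$
If $P/2<R\le P$, then every nonzero frequency has $R|\xi|>1/2$, so $Q_u\lesssim(R/u)^{2q-d}Q_R$ for all $u\ge R$. In that case $w(n)\le W(Y)\le w_R(n)+CR^{-\beta}$. For general $R$, double $R$ until it lies in $(P/2,P]$ and sum the geometric series. ∎

## 4. An inequality in a cube

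From now on $R$ is large, and
$$L=R^{6d+14},\qquad\square=[0,L)^d .$$
For a finite set $X\subset\square$ and $r\ge0$, define
$$\mathcal H_r(X)=\sum_{x\ne y\in X}G_R(x-y)-(2rA_R+\kappa_R)\,\#X+r^2A_RL^d .$$
Let $e_R=\min\{w(n):1\le n\le L^{d+1}\}$, so that $e\le e_R\le w(1)$.

**Proposition 6.** *We have $e_R\le e+CR^{-\theta}$. Moreover, for fixed $r_0$, all $r\in[0,r_0]$ and all finite $X\subset\square$,*
$$\mathcal H_r(X)\ge L^d\big(\varphi_e(r)-CR^{-\theta}\big).\tag{14}$$

*Proof.* We first prove (14) with $e_R$ in place of $e$. Let $n=\#X$, $P=L+R^2$, $Y=X+P\mathbb Z^d$ and $\tau=n/P^d$.

Distinct translates of $X$ are at least $R^2$ apart. By exponential decay, the $G_R$-interaction of $X$ with all its other translates is $O(P^d\tau^2/R)$. Also $A_R(P^d-L^d)\lesssim P^d/R$. Hence
$$P^{-d}\mathcal H_r(X)\ge\tau W_R(Y)+A_R(\tau-r)^2-C(1+\tau^2)/R,\tag{15}$$
where $\tau W_R(Y)$ means $0$ if $n=0$. We claim that
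$$\tau W_R(Y)\ge\varphi_{e_R}(\tau)-CR^{-\theta}(1+\tau^2)-C(\tau-r)^2.\tag{16}$$

If $\tau<R^{-d}$, then $\tau W_R(Y)\ge-\tau^2A_R-\tau\kappa_R\ge-CR^{-d-s}$, while $|\varphi_{e_R}(\tau)|\lesssim R^{-d-s}\log R$. So (16) holds.

If $\tau\ge R^{-d}$, then $1\le R\tau^{1/d}\le n^{1/d}$. By (6) and Proposition 5,
$$\tau W_R(Y)\ge\varphi_{w(n)}(\tau)-CR^{-\beta}\tau^{1+(s-\beta)/d},$$
and the last exponent lies in $[0,2]$. When $n\le L^{d+1}$ we have $w(n)\ge e_R$. Otherwise $\tau\ge2^{-d}L$ is large and $w(n)\ge e_R-C$, so replacing $w(n)$ by $e_R$ costs at most $C\tau^2\lesssim(\tau-r)^2$. This proves (16).

Put $t=|\tau-r|$ and $\alpha=\min(\frac12,1+\frac sd)$. Then $|\varphi_{e_R}(\tau)-\varphi_{e_R}(r)|\lesssim t^\alpha+t^2$ and $\tau^2\lesssim1+t^2$. By (15) and (16),
$$P^{-d}\mathcal H_r(X)\ge\varphi_{e_R}(r)-CR^{-\theta}+(A_R-C)t^2-Ct^\alpha .$$
The last two terms sum to at least $-CA_R^{-\alpha/2}$. Since $P/L=1+O(1/R)$, we have proved (14) with $e_R$ in place of $e$.

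Now let $Z$ be any periodic configuration of density one. Let $X$ be the intersection of $\square$ with a uniformly random translate of $Z$. Then $\mathbb E\,\#X=L^d$, and positivity of $G_R$ gives
$$\mathbb E\,\mathcal H_1(X)\le L^dW_R(Z)\le L^dW(Z).$$
Since $\varphi_{e_R}(1)=e_R$, it follows that $e_R-CR^{-\theta}\le W(Z)$. Taking the infimum over $Z$ proves the first assertion. Finally, (14) follows from $e_R\ge e$. ∎

**Proof of Theorem B(3).** Given a large $p$, choose $R$ with $L^{(d+1)/d}=p$. Proposition 6 gives a configuration of density one and period at most $p$ with $W\le e+Cp^{-\theta}$. Take $p=\delta^{-1/(6d+14)}$. ∎

## 5. The lower bound on a manifold

Fix a compact neighbourhood $S$ of $\operatorname{supp}\rho$ in $M$. Dilate by $\lambda=N^{1/d}$, and write
$$M'=\lambda M,\qquad S'=\lambda S,\qquad\rho'=\rho(\cdot/\lambda),\qquad m=\rho'\,d\mathrm{vol}_{M'} .$$
The measure $m$ has mass $N$, and $m(B(x,t))\lesssim t^d$ for all $x$ and $t$. For $t\le\lambda$, the set $S'$ is covered by $O(N/t^d)$ balls of radius $t$.

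For a measure $\sigma$ of mass $N$, put
$$F(\sigma)=\iint_{x\ne y}g(|x-y|)\,d(\sigma-m)(x)\,d(\sigma-m)(y).$$
We identify finite sets with their counting measures. Scaling gives $\mathcal F(X)=F(\lambda X)/N$, including when $s=0$.

In Sections 5 and 6 we take $L=1/\delta$, which determines $R$. Note that $L\le\lambda^{1/4}$.

**Lemma 7.** *For large $N$, there are $O(N/L^d)$ smooth maps $\Phi_j:\square\to M'$ with disjoint images $\Omega_j$, and numbers $\rho_j\in[0,\sup\rho]$, such that:*

- **(a)** *$(1-C\delta)|x-y|\le|\Phi_j(x)-\Phi_j(y)|\le|x-y|$, and $|\nabla^k\Phi_j|\le C_kL^{1-k}$ for $k\ge1$.*
- **(b)** *$|\rho'-\rho_j|\le\delta$ within distance $L$ of $\Omega_j$. For $x\in\Omega_j$ and $t\le L$, the volume of $M'\cap B(x,t)$ is $1+O(\delta)$ times that of a ball of radius $t$ in $\mathbb R^d$.*
- **(c)** *$S'\setminus\bigcup_j\Omega_j$ is covered by $O(\delta N)$ unit balls.*

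*Proof.* Choose a maximal $\lambda^{1/2}$-separated set $\{z_i\}\subset S'$. It has $O(\lambda^{d/2})$ elements. Within distance $10\lambda^{1/2}$ of $z_i$, the manifold $M'$ is a graph over its tangent plane. The graph function has gradient $O(\lambda^{-1/2})$ and $k$-th derivatives $O(\lambda^{1-k})$ for $k\ge2$. Precompose the graph map with a dilation by $1-C\delta$, so that it becomes $1$-Lipschitz.

Tile the tangent plane by translates of $\square$. Keep those whose image lies in
$$\{x:|x-z_i|<2\lambda^{1/2},\ \ |x-z_i|<|x-z_l|\text{ for all }l\ne i\}.$$
The resulting cells are disjoint and satisfy (a) and the volume estimate in (b).

Consider an uncovered point of $S'$ with nearest net point $z_i$. It lies within distance $CL$ of the hyperplane bisecting $z_i$ and some $z_l$ with $|z_i-z_l|\le3\lambda^{1/2}$. For each $i$ there are $O(1)$ such hyperplanes, and their normals are nearly tangent to $M'$ near $z_i$. So the uncovered points lie in $O(\lambda^{d/2}\cdot L\lambda^{(d-1)/2})=O(\delta N)$ unit balls.

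Finally, discard each cell on whose $L$-neighbourhood $\rho'$ oscillates by more than $\delta$. For every point $x$ of such a cell, $\rho'$ oscillates by more than $\delta$ on $B(x,\lambda^{1/2})$. By Markov's inequality, the discarded cells have total volume at most $N\omega(\lambda^{-1/2})/\delta\le\delta N$. Hence (c) still holds. Let $\rho_j$ be any value of $\rho'$ on $\Omega_j$. ∎

**Proof of Theorem B(1).** Let $X\subset M'$ have $N$ points. By (2) and (3),
$$F(X)\ge\sum_{x\ne y\in X}G_R(x-y)-\sum_{x\in X}\big(2\,G_R*m(x)+\kappa_R\big)+\int G_R*m\,dm.\tag{17}$$
Write $G_R*m(x)=\int_0^\infty(-G_R'(t))\,m(B(x,t))\,dt$. This shows that $G_R*m\lesssim A_R\lesssim R^{d+2}$ everywhere. By (b), it also shows that $G_R*m=A_R(\rho_j+O(\delta))$ on $\Omega_j$.

Since $G_R\ge0$, we may drop the interactions between different regions in (17) and restrict the last integral to the cells. There are three kinds of regions.

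*The cells.* Put $r_j=\rho_j+C\delta$. As $G_R$ is decreasing and $\Phi_j$ is $1$-Lipschitz, Proposition 6 shows that $\Omega_j$ contributes at least
$$\mathcal H_{r_j}\big(\Phi_j^{-1}(X)\big)-C\delta A_RL^d\ge L^d\big(\varphi_e(r_j)-CR^{-\theta}\big).$$
By (a)–(c) and the Hölder continuity of $\varphi_e$, these contributions sum to at least $N\int_M\varphi_e(\rho)-CNR^{-\theta}$.

*The rest of $S'$.* Partition it into $O(\delta N)$ sets of diameter at most $2$. A set containing $k$ points contributes at least
$$G_1(2)\,k(k-1)-CR^{d+2}k\ge-CR^{2d+4}.$$
The total is at least $-CN/R$.

*All other points.* They are at distance $\gtrsim\lambda$ from $\operatorname{supp}m$, so $G_R*m\le1/R$ at each of them. Also $\kappa_R\le CR^{-\theta}$ for large $R$. Their total contribution is at least $-CNR^{-\theta}$.

Adding the three bounds completes the proof. ∎

## 6. The construction

### 6.1 Unbiased rounding

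Let $s_*=\max(1,-s)$, so that $s_*<d$. Then $-g(r)\lesssim t^{s_*}$ whenever $r\le t$ and $t\ge1$. Call an atom *fractional* if its mass lies in $(0,1)$.

**Lemma 8.** *Let $\sigma\ge0$ be a measure of mass $N$ on $S'$. Suppose it is the sum of a measure $\sigma_0\geq 0$ with bounded density and finitely many atoms of mass at most $1$. Suppose also that the mass of $\sigma_0$ plus the number of fractional atoms is at most $\varepsilon N$, where $1/N\le\varepsilon\le1$. Then there is a random $N$-point set $X$ with*
$$\mathbb E\sum_{x\in X}\delta_x=\sigma,\qquad\mathbb E\,F(X)\le F(\sigma)+CN\varepsilon^{1-s_*/d}.$$

*Proof.* Partition $S'$ into $O(\varepsilon N)$ sets of diameter at most $\varepsilon^{-1/d}$. We can then write $\sigma_0=\sum_ip_i\pi_i$ with $O(\varepsilon N)$ terms, where $0<p_i\le1$ and each $\pi_i$ is the normalized restriction of $\sigma_0$ to one of these sets.

Sample independent points $Z_i\sim\pi_i$ and replace $\sigma_0$ by $\sum_ip_i\delta_{Z_i}$. Almost surely all atoms are at distinct locations. The mean measure is unchanged, and the expected change in $F$ is
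$$-\sum_ip_i^2\iint g(|x-y|)\,d\pi_i(x)\,d\pi_i(y)\le C\varepsilon N\cdot\varepsilon^{-s_*/d}.$$
There are now at most $C\varepsilon N$ fractional atoms.

While $k\ge2$ fractional atoms remain, choose a closest pair $x,y$ among them, with masses $p,p'$. Then $|x-y|\lesssim(N/k)^{1/d}$. Replace the masses by $p+\xi$ and $p'-\xi$, where $\xi$ has mean zero and takes the two values
$$\min(1-p,\,p')\qquad\text{and}\qquad-\min(p,\,1-p').$$
At least one of the two masses becomes $0$ or $1$, and the mean measure is again unchanged.

Because the diagonal is excluded, $F$ is affine in each mass separately. Its conditional expected change is therefore
$$-2\,g(|x-y|)\,\mathbb E\xi^2\le C(N/k)^{s_*/d}.$$
The number $k$ decreases at each step. It cannot equal $1$, because the total mass is an integer. So the process ends with an $N$-point set, and the total expected change is at most
$$C\sum_{k\le C\varepsilon N}(N/k)^{s_*/d}\lesssim N\varepsilon^{1-s_*/d}.\qquad∎$$

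### 6.2 Proof of Theorem B(2)

The given configuration $Y$ has period at most $R$.

**The patches.** Use only the cells with $\rho_j\ge2/R$. For these, now put $r_j=(1-C_1\delta)(\rho_j-\delta)\ge1/R$. By Lemma 7, we can choose $C_1$ so that $(\Phi_j)_*(r_j\,dx)\le m$ on $\Omega_j$.

The configuration $Y_j=r_j^{-1/d}Y$ has density $r_j$ and period at most $R^2$. Let $\Pi_j$ be a fundamental parallelepiped of its period lattice, with a vertex at $0$ and diameter at most $dR^2$. Choose independent uniform points $t_j\in\Pi_j$, and let
$$f_j=\sum_{y\in Y_j+t_j}\delta_y-r_j\,dx .$$

Let $\ell=\sqrt L$. Choose a smooth $\chi:\mathbb R^d\to[0,1]$ with $|\nabla^k\chi|\le C_k\ell^{-k}$. We require that $\chi$ vanish within distance $\ell$ of $\mathbb R^d\setminus\square$ and equal $1$ at distance at least $2\ell$ from that set. Define
$$\chi_j=\chi*\frac{\mathbf 1_{\Pi_j}}{|\Pi_j|},\qquad\sigma=m+\sum_j(\Phi_j)_*(\chi_jf_j).$$

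Every translate of $-\Pi_j$ is a fundamental domain, so $\int\chi_j\,df_j=0$. Hence $\sigma$ has mass exactly $N$. It is nonnegative by the choice of $r_j$. Since $\mathbb Ef_j=0$, we have $\mathbb E\sigma=m$.

The absolutely continuous part of $\sigma$ has mass
$$N-\sum_jr_j\int\chi\lesssim N(\delta+1/R+\ell/L).$$
There are $O(N\ell/L)$ fractional atoms. Apply Lemma 8 with $\varepsilon=C/R$, and let $X$ be the resulting set. Its mean counting measure is $m$, and
$$\mathbb E\,F(X)\le\mathbb E\,F(\sigma)+CNR^{-\theta}.\tag{18}$$

The $f_j$ are independent with mean zero, so distinct patches have zero expected interaction. Fubini's theorem applies here because $\mathbb E|f_j|=2r_j\,dx$ and $g$ is locally integrable. Thus $\mathbb E F(\sigma)=\sum_j\mathbb EF_j$, where
$$F_j=\iint_{x\ne y}g(|\Phi_j(x)-\Phi_j(y)|)\,\chi_j(x)\chi_j(y)\,df_j(x)\,df_j(y).$$
We claim that, uniformly in $t_j$,
$$F_j=L^dr_jW(Y_j)+O(L^d/R).\tag{19}$$
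To prove this, put $T=R^3$ and $g_T(r)=g(r)\eta(r/T)$, and split $g=(g-g_T)+g_T$.

**The far part.** For fixed $y\in\square$, let
$$\psi(x)=\chi_j(x)\,(g-g_T)(|\Phi_j(x)-\Phi_j(y)|).$$
This function is smooth and compactly supported in the interior of $\square$. By Lemma 7(a) and $T\le\ell\le L$, we have $|\nabla^k\psi|\le C_kL^2T^{-k}$. Lemma 3 gives
$$\Big|\int\psi\,df_j\Big|\le C_kL^{d+2}R^{-k}.$$
Choose $k=k(d)$ so large that this is $O(1/R)$. Integrating in $y$ shows that the far part of $F_j$ is $O(L^d/R)$.

**The near part.** Let $g^\sharp(r)=(1+|g(r)|)\mathbf 1_{r\le3T}$. For every translate $\Pi$ of $\Pi_j$,
$$\int_{x\in\Pi}\int_{y\ne x}g^\sharp(|x-y|)\,d|f_j|(y)\,d|f_j|(x)\lesssim T^{d+2}|\Pi|.\tag{20}$$
Indeed, with $C_2=(\sup\rho)^{1/d}$, (2) gives $g^\sharp(r)\lesssim T^2\mathbf 1_{r\le3T}+G_1(C_2r)$. The first term satisfies (20) because balls of radius $3T$ have $|f_j|$-mass $O(T^d)$. For the second term, the parts involving Lebesgue measure are $O(|\Pi|)$, as $G_1$ is integrable. Since $r_j^{1/d}\le C_2$, the part involving two atoms is at most
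$$r_j|\Pi|\,\big(W_1(Y)+A_1+\kappa_1\big)\lesssim|\Pi|.$$
Here we used $W_1(Y)\le W(Y)\le C_0$. This proves (20).

By Lemma 7(a),
$$\big|g_T(|\Phi_j(x)-\Phi_j(y)|)-g_T(|x-y|)\big|\lesssim\delta\,g^\sharp(|x-y|).$$
So replacing $\Phi_j$ by the identity changes the near part by $O(\delta T^{d+2}L^d)$.

Next, split the $x$-integral into period cells $\Pi$. Suppose $\Pi$ is at distance more than $3\ell+2T$ from $\mathbb R^d\setminus\square$. Then both cutoffs equal $1$ wherever $g_T(|x-y|)\neq0$, and by periodicity $\Pi$ contributes exactly $r_j|\Pi|\,W^T(Y_j)$. The other period cells meeting $\square$ have total volume $O(\ell L^{d-1})$, and (20) controls their contribution. It also shows that $r_j|W^T(Y_j)|\lesssim T^{d+2}$. Hence the near part equals
$$L^dr_jW^T(Y_j)+O\big(T^{d+2}L^d(\delta+\ell/L)\big).$$
This error is $O(L^d/R)$, because $T^{d+2}=R^{3d+6}$ and $\ell/L=R^{-3d-7}$. Finally, (4) with $p=R^2$ and $k=3d+7$ gives $W^T(Y_j)=W(Y_j)+O(1/R)$. This proves (19).

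**Conclusion.** By (6), $r_jW(Y_j)=\varphi_{W(Y)}(r_j)$. Sum (19) over $j$, using Lemma 7 and the fact that $\rho'\le3/R$ on the unused cells. This gives
$$\mathbb E\,F(\sigma)=N\int_M\varphi_{W(Y)}(\rho)+O(NR^{-\theta}).$$
By (18), the set $\lambda^{-1}X$ has the required properties. This completes the proof of Theorem B. ∎

## 7. Consequences

**Proof of Theorem A.** Take $\rho=1/|M|$. Then $\omega=0$, and transitivity gives $U^\mu\equiv I$ on $M$. Apply Theorem B. ∎

**Proof of Corollary 1.** Universal optimality of a covolume-one lattice $\Lambda$ implies that, for every Gaussian $\phi(r)=\exp(-tr^2)$ with $t>0$ and every periodic $Y$ of density one,
$$\frac1n\sum_i\sum_{y\in Y\setminus\{y_i\}}\phi(|y-y_i|)\ge\sum_{x\in\Lambda\setminus0}\phi(|x|).\tag{21}$$
This is proved in [CKMRV] for $E_8$ and the Leech lattice, and announced in [OAI] for the triangular lattice. Since $G_R$ is a positive mixture of Gaussians, $W_R(Y)\ge W_R(\Lambda)$. Let $R\to\infty$ and use (1). ∎

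**Proof of Corollary 2.** For $\mathrm{SO}(3)\subset\mathbb R^9$ we have $I=-(1+\log2)/2$ by [BCFL], and $|M|=16\sqrt2\,\pi^2$. Theorem A gives the expansion, with
$$C_{\mathrm{SO}(3)}=e_{3,0}+\tfrac13\log(16\sqrt2\,\pi^2)=e_{3,0}+1.80287\ldots$$

To bound $e_{3,0}$, note that Section 2 applies equally with $b(r)=\exp(-\pi r^2)$. Let $E_1$ be the exponential integral and $\gamma_{\rm E}$ Euler's constant. With this choice of $b$,
$$G_R(r)=\tfrac12E_1(\pi r^2/R^2),\qquad A_R=R^3/3,\qquad\kappa_R=\tfrac12(\gamma_{\rm E}+\log\pi)-\log R .$$
For the body-centred cubic lattice $\Lambda$ of covolume one, (5) gives
$$e_{3,0}\le W(\Lambda)=\frac12\sum_{x\in\Lambda\setminus0}E_1(\pi|x|^2)+\frac12\sum_{\xi\in\Lambda^*\setminus0}\frac{\Gamma(\frac32,\pi|\xi|^2)}{(\pi|\xi|^2)^{3/2}}-\frac13-\kappa_1 .$$
The two sums are $0.0485\ldots$ and $0.0648\ldots$, and $\kappa_1=0.86097\ldots$. Hence $W(\Lambda)<-1.1375$.

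For the lower bound we use the theorem of Cohn and de Courcy-Ireland [CC]. In dimension three and at density one, it bounds the left side of (21) from below by
$$\frac23\sum_{k\ge1}(1+z_k^2)\,\phi\big(z_k/(6\pi^2)^{1/3}\big),$$
where $z_1=4.49340\ldots$, $z_2=7.72525\ldots$, and so on are the positive zeros of $J_{3/2}$. The bound extends to the Gaussian mixture $G_{\sqrt2}$, for which the first two terms sum to more than $0.3121$. Thus every periodic $Y$ of density one satisfies
$$W(Y)\ge W_{\sqrt2}(Y)\ge0.3121-\tfrac{2\sqrt2}3-\kappa_{\sqrt2}>-1.1452 .$$
The two bounds on $e_{3,0}$ give the stated bounds on $C_{\mathrm{SO}(3)}$. ∎

We end with four further consequences.

**Explicit constructions.** Theorem B(2) with the body-centred cubic lattice gives random subsets of $\mathrm{SO}(3)$ whose expected energy has linear coefficient below $0.666$, for all large $N$. With the triangular lattice, it gives random subsets of $\mathbb S^2$ whose expected logarithmic energy exceeds the Brauchart–Hardin–Saff prediction by at most $O(N^{1-\theta})$, unconditionally. For comparison, Kabra et al. [K26] obtain the better excess $O(N^{2/3})$ with a deterministic construction, under an unproved locality assumption.

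**Discrepancy.** By Stolarsky's invariance principle, the squared $L^2$ spherical cap discrepancy of $X\subset\mathbb S^d$ is a fixed multiple of $N^{-2}E(X)-I$ with $s=-1$. Theorem A therefore shows that the minimal discrepancy is asymptotic to $c_dN^{-1/2-1/(2d)}$ for every $d\ge2$. The constant $c_d$ is positive by Beck's lower bound.

**External fields and general surfaces.** Let $\Xi:M\to\mathbb R$. Suppose $2U^\mu+\Xi\ge c_0$ on $M$, with equality $\mu$-almost everywhere, so that $\mu$ is the equilibrium measure. The term $N\sum_{x\in X}(2U^\mu+\Xi-c_0)(x)$ is always nonnegative, and it vanishes almost surely for the set in Theorem B(2). Hence, for $s\ne0$,
$$\inf_{\#X=N}\Big(E(X)+N\sum_{x\in X}\Xi(x)\Big)=\Big(I+\int\Xi\,d\mu\Big)N^2+\Big(e_{d,s}\int_M\rho^{1+s/d}+O(\delta^\theta)\Big)N^{1+s/d}.$$
The analogous formula holds for $s=0$. For $M=\mathbb R^d$, this extends the ground-state expansion of [PS] to all $-2<s<d$, for densities as in Theorem B. With $\Xi=0$ and $s=1$, it applies to Thomson's problem on any smooth closed connected surface in $\mathbb R^3$. There the equilibrium density is smooth and its potential is constant on the surface.

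**Jellium and the uniform electron gas.** Take $M=\mathbb R^d$ and $\rho=\mathbf 1_\Omega$, with $\Omega$ bounded, $|\Omega|=1$ and $|\partial\Omega|=0$. Then $\inf\mathcal F$ is the jellium energy per particle. The infimum of $\mathbb E\mathcal F$ over random sets with mean counting measure $N\mu$ is the energy per particle of the uniform electron gas. By Theorem B, both converge to the periodic energy $e_{d,s}$. This equality was known in the range $s\ge d-2$; see [CP, LLS, L]. It holds for all $-2<s<d$.
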